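\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}
\def\a{\mathbf{a}}\def\b{\mathbf{b}}\def\e{\mathbf{e}}\def\g{\mathbf{g}}
\def\u{\mathbf{u}}\def\v{\mathbf{v}}\def\x{\mathbf{x}}\def\y{\mathbf{y}}
\def\1{\mathbf{1}}\def\bD{\mathbf{D}}
\def\cA{\mathcal{A}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}\def\cU{\mathcal{U}}
\def\hA{\widehat{\mathcal{A}}}\def\hV{\widehat{V}}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}\def\Tr{\operatorname{Tr}}
\def\Log{\operatorname{Log}}\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}\def\diag{\operatorname{diag}}
\def\eps{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\newtheorem{theorem}{Theorem}[section]
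\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Anisotropic local law for arbitrary covariance and aspect ratio]{Anisotropic local law for sample covariance matrices with arbitrary covariance and aspect ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove optimal local laws for $K=N^{-1}\sum_{i=1}^N\g_i\g_i^*$, where $\g_1,\ldots,\g_N\in\R^n$ are independent and centered with common covariance $\Sigma$, assuming only that quadratic forms in the whitened vectors concentrate. By work of Fan, Ma, Paquette and Wang and of Ma and Misiakiewicz, the anisotropic law was known under such a hypothesis when $n\asymp N$, $\Sigma$ is bounded, and the spectral parameter lies in a regular domain. We remove all three restrictions. Our constants depend on neither $n$ nor $\Sigma$, so cusps, hard edges, spikes and power-law spectra are covered by one statement. We also obtain rigidity of the whole spectrum, delocalization of eigenvectors, and exact separation down to the fluctuation scale of the edges. The anisotropic error bound is attained for every $\Sigma$, and in polynomial dimension the concentration hypothesis is necessary. The proof reveals the columns one at a time and follows an approximate martingale from the deterministic equivalent to the resolvent.
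\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Sample covariance matrices and their deterministic equivalents}

Let $\g_1,\ldots,\g_N\in\R^n$ be independent centered observations with covariance $\Sigma$, and put $X=N^{-1/2}[\g_1,\ldots,\g_N]$. Principal component analysis, ridge regression and kernel methods are governed by the sample covariance matrix and the Gram matrix,
\[K=XX^*\in\R^{n\times n},\qquad \widetilde K=X^*X\in\R^{N\times N}.\]
We write $R(z)=(K-z)^{-1}$ and $\widetilde R(z)=(\widetilde K-z)^{-1}$ for their resolvents at $z=E+i\eta$. The eigenvalue distribution of $\widetilde K$ is approximated by the deformed Marchenko-Pastur law $\mu$ \cite{MP67,SC95}. This is a probability measure on $[0,\|\Sigma\|(1+\sqrt{n/N})^2]$. Its Stieltjes transform $m(z)=\int(t-z)^{-1}d\mu(t)$ is, for $z\in\C^+$, the unique solution in $\C^+$ of
\begin{equation}\label{eq:MP}
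z=-\frac1m+\frac1N\sum_{\alpha=1}^n\frac{\sigma_\alpha}{1+\sigma_\alpha m},
\end{equation}
where $\sigma_1,\ldots,\sigma_n$ are the eigenvalues of $\Sigma$.

\subsection{Local laws on regular domains}

An anisotropic local law approximates the resolvent in each fixed direction, at resolutions $\eta$ just above the eigenvalue spacing. For deterministic unit vectors $\u_1,\u_2$ it reads
\begin{equation}\label{eq:known}
\big|\u_1^*\big(R(z)+z^{-1}(I+m\Sigma)^{-1}\big)\u_2\big|\prec\Psi(z):=\sqrt{\frac{\Im m}{N\eta}}+\frac1{N\eta}.
\end{equation}
Knowles and Yin \cite{KY17} proved \eqref{eq:known} for separable data, meaning linear images of vectors with independent entries. Fan, Ma, Paquette and Wang \cite[Theorem 2.8]{FMPW26} replaced separability by concentration of quadratic forms and a structural condition on all cumulant tensors. Ma and Misiakiewicz \cite[Theorem 2.4]{MM26} then removed the cumulant condition. Theirs is the strongest result we know of for non-separable data.

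\subsection{Beyond regular spectra: the main question}

Both \cite{FMPW26} and \cite{MM26} assume that $n\asymp N$, that $\|\Sigma\|$ is bounded, and that a positive fraction of the $\sigma_\alpha$ is bounded below. They also confine $z$ to a \emph{regular domain}. On such a domain $|z|\asymp1$, the numbers $1+\sigma_\alpha m$ stay away from zero, $\Im m$ behaves as in the bulk or at a square-root edge, and \eqref{eq:MP} is stable. These conditions exclude cusps, small gaps, the hard edge, neighborhoods of spikes, and the decaying spectra that are typical of kernel models. We therefore ask:
\begin{center}
\emph{Does concentration of quadratic forms give the optimal local law for every $n$, $\Sigma$ and $z$?}
\end{center}

\subsection{Main contributions}

We show that it does.
\begin{enumerate}[label=(\roman*)]
\item \textbf{Anisotropic local law without regularity} (Theorem \ref{thm:aniso}). For all $n$, $\Sigma$ and $z\in\C^+$, and all deterministic unit vectors $\v_1,\v_2\in\C^N$,
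\begin{equation}\label{eq:gram}
|\v_1^*(\widetilde R(z)-m(z)I)\v_2|\prec\Psi(z).
\end{equation}
The other blocks of the linearized resolvent obey the same bound in a norm adapted to $\Sigma$. Away from the support the term $(N\eta)^{-1}$ can be dropped, and $z$ may be real. The variant in Theorem \ref{thm:prop} contains the two theorems of \cite{FMPW26,MM26} quoted above.
\item \textbf{Rigidity and exact separation} (Theorem \ref{thm:avg}, Corollary \ref{cor:rigid}). The eigenvalue counting function is within $N^\eps$ of its prediction on the whole real line. It equals its prediction in every gap, once the distance to the support exceeds the local fluctuation scale by a factor $N^\eps$.
\item \textbf{Sharpness} (Proposition \ref{prop:sharp}). The anisotropic bound is attained for every $\Sigma$. When $n\le N^C$, the conclusions in turn imply concentration of quadratic forms.
\end{enumerate}
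To our knowledge, (i) and (ii) are new in this generality even for Gaussian data. We do not try to remove the factors $N^\eps$, and we do not treat columns with different covariances.

\subsection{Related work}

\para{Other spectral regimes.}
For independent entries and $\Sigma=I$, the isotropic law for $\log n\asymp\log N$ is in \cite{BEKYY14}, and a local law at the hard edge is in \cite{CMS13}. Local laws for general $\Sigma$ with $n/N$ tending to $0$ or $\infty$ are studied in \cite{JLXZZ25}. Cusps of correlated Wigner-type matrices are treated in \cite{EHR25}. Exact separation at a fixed distance from the support is due to Bai and Silverstein \cite{BS99}, and was extended to non-separable data in \cite{FMPW26}. Chen and Lyu \cite{CL26} prove Tracy-Widom fluctuations at a regular right edge under concentration of quadratic forms.

\para{Adding one sample at a time.}
The interpolation we use is closest to that of Cheng and Montanari \cite{CM24}. They exchange multiples of $\Sigma$ for samples one at a time, and use the resulting martingale to obtain dimension-free deterministic equivalents at negative real $z$. Rank-one updates with a moving parameter also drive the barrier method of \cite{BSS12,SV13}. Here we run such an interpolation inside the spectrum, down to the optimal scale.

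\para{Characteristic flows.}
The interpolation is also a discrete form of the method of characteristics \cite{HL19,vSW19,AH20}, from which we take the pairing of Ward's identity with Gronwall's inequality. The proof in \cite{MM26} follows characteristics of an Ornstein-Uhlenbeck flow and then removes the added Gaussian noise by comparison. Our flow adds no noise, so it needs no comparison step. The linearization is that of \cite{KY17}, and the use of monotonicity to reach small $\eta$ is standard \cite{BK16}.

\subsection{Notation}

We write $\|\cdot\|$ for Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\Im A=(A-A^*)/2i$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $C_DN^{-D}$ for every $D$. We write $Y\prec Y'$ if $|Y|\le N^\eps Y'$ w.o.p.\ for every $\eps>0$. Constants depend only on those in the assumptions and on fixed exponents such as $\tau$. In particular, all estimates are uniform in $n$, $\Sigma$, $z$ and the test vectors. Test vectors are deterministic, and $N$ is large.

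\section{Main results}

\subsection{Assumptions}

Throughout, $\g_1,\ldots,\g_N$ are independent with $\E\g_i=0$ and $\E\g_i\g_i^*=\Sigma$. They need not have the same law.

\begin{assumption}[Concentration of quadratic forms]\label{as:main}
For every $p\ge2$ and $\eps>0$ there is a constant $C_{p,\eps}$ such that, for all $i$ and all $A\in\C^{n\times n}$,
\begin{equation}\label{eq:conc}
\|\g_i^*A\g_i-\Tr\Sigma A\|_{L^p}\le C_{p,\eps}N^\eps\|\Sigma^{1/2}A\Sigma^{1/2}\|_F.
\end{equation}
\end{assumption}

This condition is preserved, with the same constants, under every linear map of the data. It therefore places no restriction on $\Sigma$. The papers \cite{FMPW26,MM26} have $\|A\|_F$ on the right side, which is a weaker requirement when $\Sigma$ has very small eigenvalues. We treat that version too.

\begin{assumption}[Unweighted concentration]\label{as:prop}
We have $n\le CN$ and $\|\Sigma\|\le C$, and \eqref{eq:conc} holds with $\|A\|_F$ in place of $\|\Sigma^{1/2}A\Sigma^{1/2}\|_F$.
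\end{assumption}

Assumptions 1 and 2 of \cite{FMPW26} imply Assumption \ref{as:prop}, by H\"older's inequality.

\subsection{Spectral domains}

For $z\in\C\setminus\supp\mu$, set
\[d(z)=\dist(z,\supp\mu),\qquad \psi(z)=\bigg(\frac1N\int\frac{d\mu(t)}{|t-z|^2}\bigg)^{1/2}.\]
On $\C^+$ we have $\psi=\sqrt{\Im m/(N\eta)}$, the first term of $\Psi$.

\begin{defi}
For $\tau\in(0,1)$, let
\[\bD_\tau=\{z\in\C^+:N\eta\Im m\ge N^\tau\},\qquad
\bD_\tau^*=\{z\in\C\setminus\supp\mu:(Nd(z)\psi(z))^2\ge N^\tau\}.\]
For $z=E+i\eta\ne0$ with $\eta\ge0$, let $z_\tau$ be the lowest point of $\bD_\tau$ on the half-line $\{E+iy:y\ge\eta\}$.
\end{defi}

Since $d(z)\ge\eta$, we have $\bD_\tau\subseteq\bD_\tau^*$. The quantity $N\eta\Im m$ is a smoothed count of the eigenvalues predicted within $\eta$ of $E$. It is continuous and nondecreasing in $\eta$, with limits $N\mu(\{E\})$ and $N$. By Lemma \ref{lem:det}, $\mu$ has no atom away from $0$. Hence $z_\tau$ exists, and $N\Im z_\tau\Im m(z_\tau)=N^\tau$ when $z\notin\bD_\tau$.

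\subsection{Local law for the Stieltjes transform}

Let $\lambda_1,\ldots,\lambda_N$ be the eigenvalues of $\widetilde K$, and put
\[m_N(z)=N^{-1}\Tr\widetilde R(z),\qquad \cN(E)=\#\{j:\lambda_j\le E\}-N\mu((-\infty,E]).\]

\begin{theorem}[Averaged law and exact separation]\label{thm:avg}
Suppose Assumption \ref{as:main} holds, and fix $\tau\in(0,1)$.
\begin{enumerate}[label=(\alph*)]
\item We have $|m_N-m|\prec(N\eta)^{-1}$ for $z\in\C^+$, and $|m_N-m|\prec(Nd(z))^{-1}$ for $z\in\bD_\tau^*$.
\item For real $E\in\bD_\tau^*$, w.o.p.\ $\cN(E)=0$ and $\min_j|\lambda_j-E|\ge d(E)/10$.
\end{enumerate}
\end{theorem}

Applying (b) at two points of one gap shows that there is no eigenvalue between them.

\begin{coro}[Rigidity]\label{cor:rigid}
Under Assumption \ref{as:main}, $\sup_{E\in\R}|\cN(E)|\prec1$.
\end{coro}

\subsection{Anisotropic local law for the linearized resolvent}

Define
\[\cG(z)=\begin{bmatrix}-I_n&X\\X^*&-zI_N\end{bmatrix}^{-1}=\begin{bmatrix}zR&X\widetilde R\\ \widetilde RX^*&\widetilde R\end{bmatrix},\qquad
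\cM(z)=\begin{bmatrix}-(I+m\Sigma)^{-1}&0\\0&mI_N\end{bmatrix}.\]
We measure a test vector $\a=(\u,\v)\in\C^n\oplus\C^N$ by the seminorm
\[|\a|_z^2=\|\Sigma^{1/2}(I+m(z)\Sigma)^{-1}\u\|^2+\|\v\|^2.\]
It is chosen so that $\Im\a^*\cM\a=|\a|_z^2\Im m$.

\begin{theorem}[Anisotropic local law]\label{thm:aniso}
Suppose Assumption \ref{as:main} holds. Fix $\tau\in(0,1)$, and let $\a,\b\in\C^{n+N}$.
\begin{enumerate}[label=(\alph*)]
\item For $z\in\bD_\tau^*$,
\[|\a^*(\cG(z)-\cM(z))\b|\prec\psi(z)\,|\a|_z|\b|_z.\]
\item For every $z\in\C^+$, w.o.p.
\begin{equation}\label{eq:allz}
|\a^*(\cG(z)-\cM(z))\b|\le N^{2\tau}\Psi(z)\,|\a|_{z_\tau}|\b|_{z_\tau}.
\end{equation}
If $n,\|\Sigma\|\le N^C$, then w.o.p.\ this holds simultaneously for all $z\in\C^+$ with $N^{-C}\le|z|\le N^C$.
\end{enumerate}
\end{theorem}

For $\a=(0,\v)$ we have $|\a|_z=\|\v\|$ at every $z$. As $\tau$ is arbitrary, (b) gives \eqref{eq:gram}.

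\begin{coro}[Delocalization]\label{cor:deloc}
Suppose Assumption \ref{as:main} holds and $n,\|\Sigma\|\le N^C$. Fix $\tau\in(0,1)$, $\u\in\C^n$ and $\v\in\C^N$. Then w.o.p., for every eigenvalue $\lambda\ge N^{-C}$ and all associated unit eigenvectors $\phi$ of $K$ and $\widetilde\phi$ of $\widetilde K$,
\[|\v^*\widetilde\phi|^2\le\frac{2N^\tau}{N}\|\v\|^2,\qquad
|\u^*\phi|^2\le\frac{2N^\tau}{N\lambda}\big\|\Sigma^{1/2}(I+m(\lambda_\tau)\Sigma)^{-1}\u\big\|^2.\]
Here $\lambda_\tau$ is the point $z_\tau$ for $z=\lambda$.
\end{coro}

The second bound has the shape of the mean overlap computed by Ledoit and P\'ech\'e \cite{LP11}, and it applies to each individual eigenvector.

\begin{theorem}[Unweighted concentration]\label{thm:prop}
Suppose Assumption \ref{as:prop} holds in place of Assumption \ref{as:main}, and replace $|\a|_z$ by $\max(|\a|_z,\|\a\|)$. Then for any constants $c,C>0$, w.o.p.\ \eqref{eq:allz} holds simultaneously for all $z\in\C^+$ with $c\le|z|\le C$.
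\end{theorem}

If $z$ lies in a regular domain in the sense of \cite{FMPW26} or \cite{MM26}, then so does $z_\tau$, and $|\a|_{z_\tau}\le C\|\a\|$. The linearized resolvent of those papers is $T\cG T$ with $T=\diag(z^{-1/2}I_n,z^{1/2}I_N)$. So Theorem \ref{thm:prop} contains \cite[Theorem 2.8]{FMPW26} and \cite[Theorem 2.4]{MM26}.

\subsection{Examples}

\begin{example}[Distributions]
Assumption \ref{as:main} holds for all linear images of the following centered isotropic vectors: those with independent entries and uniformly bounded moments of each order, those with convex concentration \cite{Ada15}, and log-concave vectors of dimension at most $N^C$ \cite[Lemma 3.3]{BX25}. It also holds for all linear images of a vector that satisfies Assumption \ref{as:prop} with $\Sigma\succeq cI$. This includes the random features models of \cite{FMPW26,MM26} when their covariance is bounded below.
\end{example}

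\begin{example}[Edges and cusps]
At distance $d$ outside a regular edge, $(Nd\psi)^2\asymp Nd^{3/2}$. So Theorem \ref{thm:avg}(b) applies for $d\ge N^{-2/3+\eps}$. At a cusp with $\Im m\asymp\eta^{1/3}$, the domain $\bD_\tau$ reaches $\eta=N^{-3/4+\eps}$.
\end{example}

\begin{example}[Almost square matrices]
Let $\Sigma=I$ and $n<N$. Then $\mu$ has an atom of mass $1-n/N$ at $0$, and the rest of its support starts at $\lambda_-=(1-\sqrt{n/N})^2$. At $E=(1-\delta)\lambda_-$ with $0<\delta\le1/2$, the atom alone gives $(Nd\psi)^2\ge(N-n)\delta^2$. Hence $\lambda_{\min}(K)\ge(1-\delta)\lambda_-$ w.o.p.\ whenever $(N-n)\delta^2\ge N^\tau$.
\end{example}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
\begin{enumerate}[label=(\alph*)]
\item Suppose Assumption \ref{as:main} holds, $z\in\bD_\tau$ and $\a=(\u,0)$. Let $\e_1,\ldots,\e_N$ be the standard basis of the summand $\C^N$. Then w.o.p.
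\[\frac1N\sum_{i=1}^N|\e_i^*(\cG-\cM)\a|^2=\big(1+O(N^{-\tau/4})\big)\psi^2|\a|_z^2.\]
\item Let $\y_1,\ldots,\y_N$ be independent centered isotropic vectors in $\R^n$, with $n\le N^C$. Suppose that for each $\tau$ the conclusions of Theorems \ref{thm:avg}(b) and \ref{thm:aniso}(a) hold for $\g_i=\Sigma^{1/2}\y_i$, uniformly over orthogonal projections $\Sigma$. Then $|\y_i^*A\y_i-\Tr A|\prec\|A\|_F$ uniformly in $i$ and $A$.
\end{enumerate}
\end{proposition}

Thus, for vectors of polynomial dimension whose norms have polynomially bounded moments, Assumption \ref{as:main} is equivalent to the validity of our theorems for all $\Sigma$.

\subsection{Proof ideas}

Removing one column changes $\u^*R\u$ by about $(N\eta)^{-1}$ in the bulk. Adding $N$ such changes in quadrature gives $(\sqrt N\eta)^{-1}$, which is far larger than $\Psi$. The same loss is what led \cite{FMPW26} to a condition on cumulants.

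We start instead from $\cM$ and reveal the columns in turn, replacing each hidden column by its deterministic effect. When $k$ columns are hidden, this replacement contributes an imaginary part $(k/N)(\Im m)\Sigma$. The next column then has an effect of size only $(k+N\eta)^{-1}$, and these effects add in quadrature to $(N\eta)^{-1/2}$. The added imaginary part is a multiple of $\Sigma$, so Ward's identity controls exactly the norm in \eqref{eq:conc}. This is why $n$ and $\Sigma$ drop out. Ward's identity also bounds the linear feedback at step $k$ by essentially $1/k$, and this takes the place of stability of \eqref{eq:MP}.

Two further arguments are needed. In the last steps the added imaginary part is too small, and we transfer the damping $\eta$ from $\C^N$ to $\C^n$ by a law of large numbers over small blocks of columns. For exact separation, we follow a logarithmic determinant along the same interpolation. In a gap its increments are real except near a few zeros. Its contour integrals therefore fluctuate too little to change an integer eigenvalue count.

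\section{Martingale estimates}

We regard $\R^n$ and $\R^N$ as the summands of $\R^{n+N}$, and pad matrices with zeros. Let $P$ be the projection onto $\R^n$, and let $\e_1,\ldots,\e_N$ be the standard basis of $\R^N$. Put
\[\x_i=N^{-1/2}\g_i,\qquad S=\Sigma/N,\qquad w=-1/m.\]
Then \eqref{eq:MP} says that $w=z+\Tr S\cM$. In particular $\Im w=\Im m/|m|^2\ge\eta$.

For $0\le k\le N$, let $\cF_k=\sigma(\g_{k+1},\ldots,\g_N)$ and $\E_k=\E[\,\cdot\mid\cF_k]$. Define the $\cF_k$-measurable complex symmetric matrix
\[H_k=-P-kmS-w\sum_{i\le k}\e_i\e_i^\top+\sum_{i>k}\big(\x_i\e_i^\top+\e_i\x_i^\top-z\e_i\e_i^\top\big).\]
For $z\in\C^+$ we have $-\Im H_k\succeq k(\Im m)S+\eta(I-P)$. A null vector of $H_k$ is therefore annihilated by $I-P$ and by $kS$, and then also by $P$. So $H_k$ is invertible. The same argument applies to any minor obtained by deleting some of the coordinates $\e_i$. Set
\[\cG_k=H_k^{-1},\quad W_k=S^{1/2}\cG_kS^{1/2},\quad \theta_k=\Tr S(\cG_k-\cM),\quad
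D_k=\frac{\det H_k}{\det H_N}\,e^{(N-k)(1+zm)}.\]
Then $\cG_N=\cM$ and $\cG_0=\cG$. Let $F_k$ be the analytic logarithm of $D_k$ on $\C^+$ that tends to $0$ at $i\infty$. The control parameters are
\[s=\frac{\Im m}{|m|}=|m|\Im w\le1,\qquad \ell=\frac{N\eta}{\Im w}\le N,\qquad r_k=k+\ell.\]
Note that $r_0s^2=N\eta\Im m$ and $|m|r_0^{-1/2}=\psi$. A \emph{box} is a deterministic set of the form $\{|E-E_0|\le N^Cy_0,\ y_0\le\eta\le N^Cy_0\}$ with $y_0>0$. All our results rest on the following lemma.

\begin{lemma}\label{lem:flow}
Suppose Assumption \ref{as:main} holds, and fix $\tau>0$. For all $z\in\C^+$ and $k$ with $r_ks^2\ge N^\tau$,
\[|m|\big(\|W_k\|_F+|\theta_k|\big)\prec r_k^{-1/2},\qquad
|\a^*(\cG_k-\cM)\b|\prec|m|r_k^{-1/2}|\a|_z|\b|_z,\qquad |F_k|\prec1.\]
In particular, w.o.p.
\begin{equation}\label{eq:im}
\Im\a^*\cG_k\a\le2|\a|_z^2\Im m,\qquad \Im\Tr W_k\le2\Im w.
\end{equation}
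These bounds hold simultaneously for all such $z$ in any given box.
\end{lemma}

\subsection{Preliminaries}

\begin{lemma}[Deterministic bounds]\label{lem:det}
\begin{enumerate}[label=(\alph*)]
\item On $\C\setminus\supp\mu$ we have $m\ne0$, $1+\sigma_\alpha m\ne0$ and $|1+zm|\le\sqrt{n/N}$. In particular, $\mu$ has no atom away from $0$.
\item Let $E\in\R\setminus\supp\mu$, $d=d(E)$ and $m_1=m'(E)$. Then $|m(E)|\ge c\,dm_1$. For $|\zeta-E|\le2d/3$ and $\Im\zeta\ge0$,
\[|m'(\zeta)|\le N\psi(\zeta)^2\asymp m_1,\quad \Im m(\zeta)\asymp m_1\Im\zeta,\quad |m(\zeta)|\asymp|m(E)|,\quad |\a|_\zeta\asymp|\a|_E.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_\alpha=\sigma_\alpha m/(1+\sigma_\alpha m)$. On $\C^+$, equation \eqref{eq:MP} gives $1+zm=N^{-1}\sum t_\alpha$, and its imaginary part gives $N^{-1}\sum|t_\alpha|^2\le1$. Part (a) follows by Cauchy-Schwarz and continuity.

For (b), we have $|t-\zeta|\asymp|t-E|$ when $t\in\supp\mu$ and $|\zeta-E|\le3d/4$. This gives the first two estimates, and $m'\asymp m_1$ on $[E-3d/4,E+3d/4]$. Let $f=m$, or $f=m+1/\sigma_\alpha$ with $\sigma_\alpha>0$. By (a), $f$ has no zero on this interval. So $|f(x)|\ge c\,dm_1$ for real $x$ with $|x-E|\le2d/3$. On the disc of radius $2d/3$ it follows that
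\[|f(x+iy)|\ge\max\big(|f(x)|-Cm_1|y|,\ cm_1|y|\big)\ge c'dm_1.\]
Since $f$ varies by at most $Cdm_1$ on this disc, all values of $|f|$ there are comparable.
\end{proof}

An analytic $f$ on $\C^+$ with $\Im f\ge0$ has a Herglotz representation $f(\zeta)=b_0+b_1\zeta+\int(\frac1{t-\zeta}-\frac t{1+t^2})d\nu(t)$ with $b_1\ge0$. The measure $\nu$ vanishes on any interval across which $f$ continues analytically with real values.

\begin{lemma}[Change of spectral parameter]\label{lem:herg}
Let $\zeta'\in\C^+$ and $\dist(\zeta,\supp\nu)\ge\delta>0$. For $\zeta\in\C^+$ one may always take $\delta=\Im\zeta$. Then
\[|f(\zeta)-f(\zeta')|\le\kappa\Im f(\zeta'),\qquad \kappa=\frac{|\zeta-\zeta'|}{\Im\zeta'}\Big(1+\frac{|\zeta-\zeta'|}{\delta}\Big).\]
If $f$ is matrix valued with $\Im f\succeq0$, then $\|f(\zeta)-f(\zeta')\|_F\le2\kappa\Im\Tr f(\zeta')$.
\end{lemma}

\begin{proof}
Write $f(\zeta)-f(\zeta')=(\zeta-\zeta')\big(b_1+\int\frac{d\nu(t)}{(t-\zeta)(t-\zeta')}\big)$ and use $|t-\zeta'|\le(1+|\zeta-\zeta'|/\delta)|t-\zeta|$. In the matrix case, apply this to every quadratic form of $f$. The real and imaginary parts of the matrix $f(\zeta)-f(\zeta')$ then lie between $\pm\kappa\Im f(\zeta')$. So each has trace norm at most $\kappa\Im\Tr f(\zeta')$.
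\end{proof}

Ward's identity $\Im\cG_k=\cG_k^*(-\Im H_k)\cG_k$ gives, for every matrix $T$ with $n+N$ rows,
\begin{equation}\label{eq:ward}
k(\Im m)\|S^{1/2}\cG_kT\|_F^2+\eta\|(I-P)\cG_kT\|_F^2\le\Im\Tr T^*\cG_kT.
\end{equation}
In particular $k(\Im m)W_k^*W_k\preceq\Im W_k$. Put $V_k=mW_k$ and $\vartheta_k=m\theta_k$. Since $\Im\Tr W_k\le\Im w+|\theta_k|$, for $k\ge1$ we obtain
\begin{equation}\label{eq:wardV}
\|V_k\|\le\frac1{ks},\qquad \|V_k\|_F^2\le\frac1k\Big(1+\frac{|\vartheta_k|}s\Big).
\end{equation}

We write $Y\prec_kb$ if $(\E_k|Y|^p)^{1/p}\le C_{p,\eps}N^\eps b$ for all $p$ and $\eps$. Suppose that $Y_j$ is $\cF_{j-1}$-measurable, $\E_jY_j=0$, and $Y_j\prec_jb_j$ with $b_j$ deterministic. Then the inequalities of Burkholder, Minkowski and Markov give
\begin{equation}\label{eq:burk}
\sum_{j>k}Y_j\prec\Big(\sum_{j>k}b_j^2\Big)^{1/2}.
\end{equation}

\subsection{One-step recursions}

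Fix $k\ge1$, and write $\x=\x_k$ and $V=V_k$. Delete the coordinate $\e_k$ from $H_k$ and from $H_{k-1}$, and let $\cA$ and $\hA$ be the padded inverses of these two minors. Both are $\cF_k$-measurable, and $\cG_k=\cA+m\e_k\e_k^\top$. The minors differ by $mS$, so the ratio of their determinants is $\det(I+V)\ne0$, and
\begin{equation}\label{eq:hat}
\hA=\cA-m\cA S\hA,\qquad S^{1/2}\hA=(I+V)^{-1}S^{1/2}\cG_k,\qquad \hV:=mS^{1/2}\hA S^{1/2}=(I+V)^{-1}V.
\end{equation}
Define $\xi=\e_k-\hA\x$, $c_k=\Tr\hV^2$, and
\[Z_k=m\x^\top\hA\x-\Tr\hV,\qquad Z_k'=m^2\x^\top\hA S\hA\x-c_k,\qquad \beta_k=\vartheta_k+Z_k-\Tr V\hV.\]
Then $\E_kZ_k=\E_kZ_k'=0$ and $\E_k\xi\xi^\top=\e_k\e_k^\top+\hA S\hA$.

\begin{lemma}\label{lem:rec}
For $z\in\C^+$, with principal logarithms,
\begin{align}
\cG_{k-1}-\cG_k&=m(\xi\xi^\top-\E_k\xi\xi^\top)+\frac{m\beta_k}{1-\beta_k}\xi\xi^\top-m^2\cA S\hA S\hA,\label{eq:recG}\\
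\vartheta_{k-1}-\vartheta_k&=Z_k'+\frac{\beta_k}{1-\beta_k}(c_k+Z_k')-\Tr V\hV^2,\label{eq:recT}\\
\Delta_k:=F_{k-1}-F_k&=\Tr\Log(I+V)+\Log(1-\beta_k)+1+zm.\label{eq:recF}
\end{align}
If $\|V\|,|\beta_k|\le1/2$, then
\begin{equation}\label{eq:Delta}
\Delta_k=-Z_k+O(\|V\|_F^2+|\beta_k|^2).
\end{equation}
Moreover, for $0\le k\le N$,
\begin{equation}\label{eq:Fprime}
F_k'=-km'\theta_k-\sum_{i>k}(\e_i^\top\cG_k\e_i-m),\qquad
F_0=\sum_j\Log(\lambda_j-z)-N\!\int\Log(t-z)\,d\mu(t).
\end{equation}
\end{lemma}

\begin{proof}
Since $\hV=V-V\hV$, we have $\beta_k=m(\x^\top\hA\x-\Tr S\cM)$. Hence $z+\x^\top\hA\x=w(1-\beta_k)$, and the Schur complement formula gives
\begin{equation}\label{eq:schur}
\cG_{k-1}=\hA+\frac m{1-\beta_k}\xi\xi^\top,\qquad \frac{\det H_{k-1}}{\det H_k}=\det(I+V)(1-\beta_k).
\end{equation}
By \eqref{eq:hat}, $\hA-\cA=-m\hA S\hA-m^2\cA S\hA S\hA$. This proves \eqref{eq:recG}. Multiplying by $mS$ and taking the trace gives \eqref{eq:recT}.

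By \eqref{eq:schur}, the two sides of \eqref{eq:recF} have the same exponential. Both vanish at $i\infty$, so it suffices to check that the branch cut is never met. The number $1-\beta_k$ is a ratio of two points of $\C^+$, so it avoids $(-\infty,0]$. If $V$ had an eigenvalue $-t\le-1$, then $W_k$ would have the eigenvalue $tw$, and $k(\Im m)W_k^*W_k\preceq\Im W_k$ would force $kt\le1$. Then $t=1$, contradicting $\det(I+V)\ne0$. Taylor expansion and $\Tr V+1+zm=\vartheta_k$ now give \eqref{eq:Delta}.

Finally, using $\Tr W_k=\theta_k+w-z$ and $mw'=-m'w$, we find
\[(\log\det H_k)'=\Tr\cG_kH_k'=-km'\theta_k+kzm'-\sum_{i>k}\e_i^\top\cG_k\e_i.\]
This gives the formula for $F_k'$. In particular $F_0'=-N(m_N-m)$, which we integrate from $i\infty$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:flow}}

Fix $z$ and a final index $k_0$ such that $L:=r_{k_0}$ satisfies $Ls^2\ge N^\tau$. All indices below are at least $k_0$. Let $\varphi=N^\eps$ with $0<\eps\le\tau/100$, and put $\omega_k=\sqrt L/r_k$. Then
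\[\sqrt L\ge s\sqrt L\ge\varphi^{50},\qquad (sr_k)^{-1}\le\omega_k\le r_k^{-1/2}.\]
We will use $\sum_{j>k}r_j^{-1-t}\le t^{-1}r_k^{-t}$ for $t>0$, and $\sum_jr_j^{-1}\le C\log N$.

If $|\a|_z=0$, then $\a$ is almost surely orthogonal to all $\x_i$, and $(\cG_k-\cM)\a=0$. Splitting into real and imaginary parts, we may therefore assume that the two test vectors are real with seminorm at most $1$. Let $\cU$ consist of these two vectors and $\e_1,\ldots,\e_N$. For $\a\in\cU$ write $a_k=\e_k^\top\a$, so that $\sum_ka_k^2\le1$. For a large absolute constant $C_0$, let $\Omega_k\in\cF_k$ be the event that, for all $\a,\b\in\cU$,
\begin{gather}
|\vartheta_k|\le\varphi^3\omega_k,\label{eq:I}\\
|\a^\top(\cG_k-\cM)\b|\le\varphi^6|m|r_k^{-1/2},\label{eq:II}\\
\|V_k\|_F\le C_0r_k^{-1/2},\qquad \|S^{1/2}\cG_k\a\|\le C_0r_k^{-1/2},\qquad \|V_k\|\le2C_0\omega_k.\label{eq:III}
\end{gather}

\para{Step 1: The probabilistic input.}
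On $\Omega_k$ we have $\|V_k\|\le1/2$. By \eqref{eq:hat}, the bounds \eqref{eq:III} then hold for $\hV$ and $S^{1/2}\hA\a$ up to a factor $2$. So on $\Omega_k$, Assumption \ref{as:main} gives
\begin{equation}\label{eq:input}
|Z_k|+|\a^\top\hA\x_k|+|m|\,\|S^{1/2}\hA\x_k\|\prec_kr_k^{-1/2},\qquad Z_k'\prec_k\omega_kr_k^{-1/2}.
\end{equation}
Here the second and third terms are handled by applying \eqref{eq:conc} to their squares. Consider the martingale differences
\[Y_k=(1+\vartheta_k)Z_k'+c_kZ_k,\qquad Y_k^{\a\b}=\a^\top(\xi\xi^\top-\E_k\xi\xi^\top)\b.\]
On $\Omega_k$ they satisfy $Y_k\prec_k\omega_kr_k^{-1/2}$ and $Y_k^{\a\b}\prec_k(|a_k|+|b_k|)r_k^{-1/2}+r_k^{-1}$. By \eqref{eq:burk}, w.o.p.\ for all $k$ and all $\a,\b\in\cU$,
\begin{equation}\label{eq:mart}
\Big|\sum_{j>k}\1_{\Omega_j}Y_j\Big|\le\varphi\omega_k,\qquad
\Big|\sum_{j>k}\1_{\Omega_j}Y_j^{\a\b}\Big|\le\varphi r_k^{-1/2},\qquad
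\Big|\sum_{j>k}\1_{\Omega_j}Z_j\Big|\le\varphi.
\end{equation}

Next let $q=\lceil\varphi^3\rceil$, and fix at least $N/(4q)$ disjoint blocks $B$ of $q$ indices in $(N/2,N]$. Put $X_B=[\x_i]_{i\in B}$ and $J_B=[\e_i]_{i\in B}$. For $k<\ell/2$, let $\cG_k^B$ be the padded inverse of $H_k$ with the coordinates in $B$ deleted. It is independent of $X_B$. Given $\cG_k^B$, the variables $\|\x_i^\top\cG_k^BT\|^2$ for $i\in B$ are independent with mean $\|S^{1/2}\cG_k^BT\|_F^2$. By \eqref{eq:conc} and \eqref{eq:burk}, w.o.p.\ their sum deviates from its expectation by at most $\varphi\sqrt q$ times this mean. So w.o.p., for all $k<\ell/2$, all blocks and all $T\in\cU\cup\{S^{1/2}\}$,
\begin{equation}\label{eq:lln}
\|X_B^\top\cG_k^BT\|_F^2\ge\frac q2\|S^{1/2}\cG_k^BT\|_F^2.
\end{equation}

We work on the event where \eqref{eq:mart} and \eqref{eq:lln} hold, and where on each $\Omega_k$ the left sides in \eqref{eq:input} are at most $\varphi$ times the right sides. This event has overwhelming probability, and Steps 2--5 are deterministic on it. We assume $\Omega_j$ for all $j>k$ and prove $\Omega_k$. Note that $|\beta_j|\le C\varphi^3r_j^{-1/2}\le1/2$ and $|c_j|\le C/r_j$ for $j>k$.

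\para{Step 2: The bound \eqref{eq:I}.}
For $j>k$ we have $\beta_j/(1-\beta_j)=\vartheta_j+Z_j+O(\varphi^6/r_j)$ and $|c_j+Z_j'|\le C\varphi/r_j$. Each of $|Z_jZ_j'|$, $|\Tr V\hV^2|$ and $\varphi^7r_j^{-2}$ is at most $C\varphi^2\omega_j/r_j$. So \eqref{eq:recT} becomes
\[\vartheta_{j-1}-\vartheta_j=c_j\vartheta_j+Y_j+O(\varphi^2\omega_j/r_j).\]
Summing from $\vartheta_N=0$ gives $|\vartheta_i|\le C\varphi^2\omega_i+\sum_{j>i}|c_j||\vartheta_j|$ for all $i\ge k$. By the discrete Gronwall inequality,
\begin{equation}\label{eq:gron}
|\vartheta_k|\le C\varphi^2\Big(\omega_k+\sum_{j>k}|c_j|\omega_j\prod_{k<i<j}(1+|c_i|)\Big).
\end{equation}
The indices $i<\ell/2$ contribute a bounded factor to the product, because $|c_i|\le C/\ell$. For $i\ge\ell/2$ we have $i\ge r_i/3$, and \eqref{eq:wardV} gives
\[|c_i|\le(1+C\omega_i)\|V_i\|_F^2\le\frac1i+\frac{C\varphi^3\omega_i}{sr_i}.\]
The last terms sum to at most $C\varphi^3/(s\sqrt L)\le1$, and the product of the factors $1+1/i$ telescopes. Hence the product in \eqref{eq:gron} is at most $Cr_j/r_k$. It follows that
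\[|\vartheta_k|\le C\varphi^2\Big(\omega_k+\frac1{r_k}\sum_{j>k}\omega_j\Big)\le C\varphi^2\omega_k\log N\le\varphi^3\omega_k.\]

\para{Step 3: The bound \eqref{eq:II}.}
Sum \eqref{eq:recG} over $j>k$. The first term is controlled by \eqref{eq:mart}. In the second, $|\a^\top\xi||\b^\top\xi|\le a_j^2+b_j^2+2\varphi^2/r_j$. The third is at most $|m|\|S^{1/2}\cG_j\a\|\|\hV\|\|S^{1/2}\hA\b\|\le C|m|r_j^{-3/2}$. Therefore
\[\frac{|\a^\top(\cG_k-\cM)\b|}{|m|}\le\frac{\varphi}{\sqrt{r_k}}+C\sum_{j>k}\frac{\varphi^3}{\sqrt{r_j}}\Big(a_j^2+b_j^2+\frac{\varphi^2}{r_j}\Big)\le\frac{C\varphi^5}{\sqrt{r_k}},\]
which proves \eqref{eq:II}. Since $s\sqrt L\ge\varphi^{50}$, the bounds \eqref{eq:I} and \eqref{eq:II} imply
\begin{equation}\label{eq:im2}
\Im\a^\top\cG_k\a\le2\Im m\quad(\a\in\cU),\qquad \Im\Tr W_k\le2\Im w.
\end{equation}

\para{Step 4: The bounds \eqref{eq:III}.}
If $k\ge\ell/2$, then $k\ge r_k/3$, and \eqref{eq:III} follows from \eqref{eq:ward}, \eqref{eq:wardV} and \eqref{eq:im2}. This case includes the start $k=N$ of the induction.

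Let $k<\ell/2$. We first need a rough bound. Apply \eqref{eq:schur} to the step from $k+1$ to $k$, and use $\Omega_{k+1}$ and \eqref{eq:input}. This gives $\|S^{1/2}\cG_k\e_i\|\le C\varphi L^{-1/2}$ for every $i$, and hence
\[\|S^{1/2}\cG_kJ_B\|\le C\varphi\sqrt{q/L}\le q^{-1/2}.\]
Let $Q=J_B^\top\cG_kJ_B$. By \eqref{eq:II}, $\|Q-mI\|\le q\varphi^6|m|L^{-1/2}\le|m|/2$, so $\|Q^{-1}\|\le2|w|$. We have the identities
\[\cG_k=\cG_k^B+\cG_kJ_BQ^{-1}J_B^\top\cG_k,\qquad X_B^\top\cG_k^B=J_B^\top-Q^{-1}J_B^\top\cG_k.\]
The first is the Schur complement formula. The second follows on multiplying the first by $J_B^\top H_k=X_B^\top-zJ_B^\top$ and using $J_B^\top\cG_k^B=0$. Combining them with \eqref{eq:lln}, we get
\begin{align*}
\sqrt q\,\|S^{1/2}\cG_kT\|_F&\le\sqrt2\,\|X_B^\top\cG_k^BT\|_F+2|w|\|J_B^\top\cG_kT\|_F\\
&\le\sqrt2\,\|J_B^\top T\|_F+5|w|\|J_B^\top\cG_kT\|_F.
\end{align*}
Square this, sum over the blocks, and use the second term of \eqref{eq:ward}. With an absolute constant $C$,
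\begin{equation}\label{eq:transfer}
N\|S^{1/2}\cG_kT\|_F^2\le C\|(I-P)T\|_F^2+C\frac{|w|^2}\eta\Im\Tr T^\top\cG_kT.
\end{equation}
Now $|w|^2\Im m/\eta=\Im w/\eta=N/\ell\ge1$. Taking $T=\a$ and $T=S^{1/2}$ and using \eqref{eq:im2} gives $\|S^{1/2}\cG_k\a\|^2\le C/\ell$ and $\|V_k\|_F^2\le C/\ell$. As $r_k\le3\ell/2\le3L/2$, all three bounds in \eqref{eq:III} follow. This completes the induction.

\para{Step 5: The determinant.}
All the events $\Omega_j$ now hold. By \eqref{eq:Delta}, \eqref{eq:mart} and $F_N=0$, we have $|F_{k_0}|\le\varphi+C\varphi^6\log N$. Since $\eps$ is arbitrary, the lemma is proved for fixed $z$.

\para{Step 6: Simultaneous bounds.}
Take an $N^{-2}y_0$-net of the admissible points of the box. It has polynomial size, so w.o.p.\ the bounds hold on the whole net. By Lemma \ref{lem:herg} and \eqref{eq:im}, moving at most $N^{-2}y_0$ from a net point has the following effects. The quantities $m$, $\Im m$, $r_k$ and $|\a|_z$ change by factors $1+O(N^{-2})$. The forms $\a^*\cG_k\b$ and $\a^*\cM\b$ change by $O(N^{-2}|m||\a|_z|\b|_z)$. Both $W_k$ and $\theta_k$ change by $O(N^{-2}|w|)$. Finally, \eqref{eq:Fprime} and $|m'|\le\Im m/\eta$ give $|F_k'|\le CN/\eta$, so $F_k$ changes by $O(N^{-1})$. These changes are negligible because $r_k\le2N$.\qed

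\section{Proofs of the main results}

\subsection{The upper half-plane}\label{sec:upper}

On $\bD_\tau$, Theorem \ref{thm:aniso}(a) is Lemma \ref{lem:flow} with $k=0$. If $z\in\bD_\tau$, the disc of radius $\eta/2$ about $z$ lies in $\bD_{\tau/2}$ by Harnack's inequality. Cauchy's estimate for $F_0'=-N(m_N-m)$ then gives $|m_N-m|\prec(N\eta)^{-1}$. Both bounds hold simultaneously on the intersection of $\bD_\tau$ with any box.

Now let $z\in\C^+\setminus\bD_\tau$, and normalize $|\a|_{z_\tau}=|\b|_{z_\tau}=1$. With $T=[\a,\b]$, apply Lemma \ref{lem:herg} to $T^*\cG T$, $T^*\cM T$, $m_N$ and $m$, taking $\zeta=z$ and $\zeta'=z_\tau$. By \eqref{eq:im}, w.o.p.\ each of them changes by at most
\[C\,\frac{\Im z_\tau}{\eta}\Im m(z_\tau)=\frac{CN^\tau}{N\eta}.\]
At $z_\tau$ the errors are w.o.p.\ at most $\Im m(z_\tau)\le N^\tau/(N\eta)$. This proves \eqref{eq:allz}. Since $\tau$ is arbitrary, it also proves the first bound of Theorem \ref{thm:avg}(a).

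Suppose that $n,\|\Sigma\|\le N^C$ and $N^{-C}\le|z|\le N^C$. Then $\Im z_\tau\ge(N|m(z_\tau)|)^{-1}\ge N^{-C'}$ by Lemma \ref{lem:det}(a). Also $\Im z_\tau\le N^{C'}$, because $Ny\Im m(E+iy)\ge N/2$ for $y\ge|E|+\max\supp\mu$. So all these points $z_\tau$ lie in one box, which completes the proof of Theorem \ref{thm:aniso}(b).

\begin{proof}[Proof of Corollary \ref{cor:deloc}]
W.o.p.\ every eigenvalue is at most $\Tr K\le N^{C'}$, so the points $z=\lambda_\tau$ lie in one box as above. At each of them $\eta\Im m=N^{\tau-1}$. By the spectral theorem, $|\v^*\widetilde\phi|^2\le\eta\Im\v^*\widetilde R\v$ and $\lambda|\u^*\phi|^2\le\eta\Im(z\u^*R\u)$. Now apply \eqref{eq:im}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
Fix $E>0$, and let $z=E_\tau=E+i\eta$. Expanding the arctangent shows that, for all real $t$,
\[\Big|\Im\Log(t-z)+\pi\1\{t\le E\}+\eta\Re\frac1{t-z}\Big|\le C\eta\Im\frac1{t-z}.\]
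Sum over $t=\lambda_j$, subtract the integral against $N\mu$, and use \eqref{eq:Fprime}. W.o.p.,
\[\pi|\cN(E)|\le|F_0(z)|+N\eta|m_N-m|+CN\eta\Im(m_N+m)\le CN^\tau.\]
The probability bound is uniform in $E$, so it extends to $E=0$ by right continuity. For $E<0$ we have $\cN(E)=0$. Both terms of $\cN$ are nondecreasing, and the second is continuous on $(0,\infty)$. It therefore suffices to take a union bound over $E=0$ and one point for each integer value of $N\mu((-\infty,E])$.
\end{proof}

\subsection{Proof of exact separation (Theorem \ref{thm:avg}(b))}

Write $d=d(E)$, $m_0=|m(E)|$ and $m_1=m'(E)$, so that $Nd^2m_1\ge N^\tau$. Set
\[\Lambda=N^{\tau/100},\qquad \rho_k=k+\frac{Nm_0^2}{m_1},\qquad h_k=\frac{\Lambda m_0}{m_1\sqrt{\rho_k}}.\]
Lemma \ref{lem:det}(b) and $m_0^2\le m_1$ give
\[cN^\tau\le\rho_k\le2N,\qquad \frac{cd}{\sqrt N}\le h_k\le h_0=\frac{\Lambda}{\sqrt{Nm_1}}\le\frac d{\Lambda^{49}}.\]
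At a point $\zeta=x+iy\in\C^+$ with $|\zeta-E|\le2d/3$, we have $r_k\asymp\rho_k$ and $r_ks^2\asymp\Lambda^2(y/h_k)^2$. Let $\cE_k\in\cF_k$ be the event that, at all such points with $y\ge h_k$,
\[\|V_k\|_F+|\vartheta_k|\le\Lambda\rho_k^{-1/2},\qquad |F_k|\le\Lambda,\qquad \max_i|\e_i^\top\cG_k\e_i-m|\le\Im m.\]
By Lemma \ref{lem:flow}, $\cE_k$ holds w.o.p. At height $y=h_k$ we have $\Im w\asymp\Lambda/(m_0\sqrt{\rho_k})$. So on $\cE_k$, at that height,
\begin{equation}\label{eq:height}
\Im\Tr W_k+\Im\Tr S\cM\le\frac{C\Lambda}{m_0\sqrt{\rho_k}}.
\end{equation}

\para{Step 1: $D_k$ has few zeros.}
The function $D_k$ is analytic in $|\zeta-E|<d$ and real on the real axis, and its zeros there are real. Let $|x-E|\le d/2$ and $0<y\le h_k$. On $\cE_k$, Lemma \ref{lem:herg} with $\zeta'=x+ih_k$ gives
\[|\theta_k(\zeta)|\le\frac{Ch_k}y\cdot\frac{\Lambda}{m_0\sqrt{\rho_k}},\qquad
|\e_i^\top\cG_k(\zeta)\e_i-m(\zeta)|\le\frac{Ch_k}y\cdot m_1h_k.\]
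By \eqref{eq:Fprime}, $|F_k'(\zeta)|\le C\Lambda^2/y$. Hence
\begin{equation}\label{eq:Flog}
|F_k(x+iy)|\le C\Lambda^2\big(1+\log(h_k/y)\big).
\end{equation}
The mean of $\log|D_k|$ over the circle of radius $d/2$ about $E+ih_0$ is therefore at most $C\Lambda^2$. Its value at the center is at least $-\Lambda$. By Jensen's formula, on $\cE_k$ the function $D_k$ has at most $C\Lambda^2$ zeros in $[E-d/4,E+d/4]$.

\para{Step 2: Each increment is an integral over a short contour.}
Fix an interval $I\subseteq[E-d/5,E+d/5]$, and let $k\ge1$. Let $\cR_k$ be the rectangle $I+i[0,h_0]$ with the open discs of radius $h_k$ about the zeros of $D_k$ removed. Let $\cR_k'$ be its $(h_k/2)$-neighborhood. Both sets are $\cF_k$-measurable.

In the gap, $W_k$ is analytic and real except at zeros of $D_k$. We may thus apply Lemma \ref{lem:herg} with $\delta=h_k/2$ at the points of $\cR_k'$ with $0\le y\le h_k$. Together with \eqref{eq:height} and reflection in the real axis, this shows that on $\cE_k$,
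\[\|V_k\|_F+|\vartheta_k|\le C\Lambda\rho_k^{-1/2}\qquad\text{throughout }\cR_k'.\]
Hence $Z_k$ is analytic on $\cR_k'$, and $Z_k\prec_k\Lambda\rho_k^{-1/2}$ at each of its points. By subharmonicity, $\sup_{\cR_k}|Z_k|^p\le Ch_k^{-2}\int_{\cR_k'}|Z_k|^p$, and the area of $\cR_k'$ is at most $CNh_k^2$. Taking $p$ large shows that w.o.p.\ $|\beta_k|\le C\Lambda^2\rho_k^{-1/2}$ throughout $\cR_k$.

On this event, \eqref{eq:recF} continues $\Delta_k$ analytically to a neighborhood of $\cR_k$. It is real on $\cR_k\cap\R$, and \eqref{eq:Delta} holds on $\cR_k$. Deform the top side $I+ih_0$ onto the rest of the boundary of $\cR_k$, and let $\Gamma_k$ be the non-real part of the new path. It consists of two vertical segments and some circular arcs. By Step 1 its length is at most $C\Lambda^2h_0$. The real segments do not contribute to the imaginary part of the integral, so
\[\Im\int_{I+ih_0}\Delta_k\,d\zeta=-\Im\int_{\Gamma_k}Z_k\,d\zeta+O(\Lambda^6h_0/\rho_k).\]
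Since $\Gamma_k$ is $\cF_k$-measurable, $\1_{\cE_k}\int_{\Gamma_k}Z_k\,d\zeta$ is a martingale difference, and it is $\prec_k\Lambda^3h_0\rho_k^{-1/2}$. Summing over $k$ with \eqref{eq:burk}, we obtain w.o.p.
\begin{equation}\label{eq:top}
\Big|\Im\int_{I+ih_0}F_0\,d\zeta\Big|\le\Lambda^7h_0.
\end{equation}

\para{Step 3: Integrality.}
At a point $x$ of the gap that is not an eigenvalue, \eqref{eq:Fprime} gives $\Im F_0(x+i0)=-\pi\cN(x)$. Since $D_0=e^{F_0}$ is real there, $\cN$ is integer valued on the gap. It is also nondecreasing there. Move the contour in \eqref{eq:top} down to $I$. By \eqref{eq:Flog}, the limit exists and the vertical sides contribute $O(\Lambda^2h_0)$. So w.o.p.
\[\Big|\int_I\cN(x)\,dx\Big|\le C\Lambda^7h_0<\frac d{10}.\]
The choice $I=[E-d/5,E-d/10]$ shows that $\cN(E-d/10)\ge0$. The choice $I=[E+d/10,E+d/5]$ shows that $\cN(E+d/10)\le0$. Therefore $\cN$ vanishes on $[E-d/10,E+d/10]$, which proves both claims.\qed

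\subsection{Proof outside the spectrum (Theorems \ref{thm:avg}(a) and \ref{thm:aniso}(a))}

Let $z=E+i\eta\in\bD_\tau^*$. By conjugation we may assume $\eta\ge0$. If $\eta\ge d(z)/100$, then $z\in\bD_{\tau/2}$ and Section \ref{sec:upper} applies. Otherwise $d:=d(E)\asymp d(z)$, $\eta\le d/99$ and $E\in\bD^*_{\tau/2}$.

By polarization it suffices to treat $f=\a^\top(\cG-\cM)\a$ for real $\a$ with $|\a|_z\le1$. By exact separation, w.o.p.\ $f$ is analytic in $|\zeta-E|<d/10$. Fix a small $\eps>0$, and put $h=N^\eps(Nm'(E))^{-1/2}$, so that $d/\sqrt N\le h\le d/100$. The points $\zeta=x+iy$ of this disc with $y\ge h$ lie in $\bD_\eps$. By Lemmas \ref{lem:flow} and \ref{lem:det}(b), w.o.p.\ $|f(\zeta)|\le N^\eps\psi(z)$ at all of them. For $0<y<h$, Lemma \ref{lem:herg} adds an error of at most $Ch^2m'(E)/y=CN^{2\eps}/(Ny)$. Since $Nd\psi(z)\ge1$, we conclude that
\[|y|\,|f(\zeta)|\le CN^{2\eps}d\,\psi(z)\qquad\text{on the circle }|\zeta-E|=d/20.\]
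On this circle $|(\zeta-E)^2-(d/20)^2|=d|y|/10$. The maximum principle for $((\zeta-E)^2-(d/20)^2)f(\zeta)$ now gives $|f(z)|\le CN^{2\eps}\psi(z)$.

For $f=m_N-m$, the same argument gives $|y||f(\zeta)|\le CN^{2\eps-1}$ on the circle. Hence $|f(z)|\le CN^{2\eps}/(Nd)$.\qed

\subsection{Proof under unweighted concentration (Theorem \ref{thm:prop})}

Here $\supp\mu$ is bounded, so $\Im z_\tau\le\max(\eta,1)$. By the argument of Section \ref{sec:upper}, it suffices to prove Lemma \ref{lem:flow} for $c\le|z|\le C$ and test vectors with $\max(|\a|_z,\|\a\|)\le1$. For such $z$ we have $|m|\asymp1$. The upper bound is Lemma \ref{lem:det}(a), and \eqref{eq:MP} gives $|1/m|\le C$ whenever $\|\Sigma\||m|\le1/2$. The proof of Lemma \ref{lem:flow} used Assumption \ref{as:main} only for \eqref{eq:input} and \eqref{eq:lln}, so we recover these two inputs.

By Assumption \ref{as:prop}, w.o.p.\ $\|(\Sigma+N^{-1/4}I)^{-1/2}\x_i\|^2\le C$ for all $i$. We use the matrix Chernoff inequality \cite[Theorem 1.1]{Tro12} in the following form. If $A_i\succeq0$ are independent $n\times n$ matrices with $\|A_i\|\le C$ and $\|\sum\E A_i\|\le1$, then $\P(\|\sum A_i\|\ge t)\le n(e/t)^{t/C}$ for $t\ge e$. After truncation it shows that w.o.p.
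\begin{equation}\label{eq:chern}
XX^*\preceq(\log N)^2(\Sigma+N^{-1/4}I).
\end{equation}

Let $\mathcal B$ be one of the matrices $\hA$ or $\cG_k^B$. Let $X'$ consist of the columns on which $\mathcal B$ depends, and suppose that $X'$ satisfies \eqref{eq:chern}. For $\a=(\u,\v)$, the vector $\phi=P\mathcal B\a$ solves
\[-\phi-tm\Sigma\phi+z^{-1}X'(X'^*\phi-\v')=\u,\]
where $t\in[0,1]$ and $\v'$ is a subvector of $\v$. Pairing with $\phi$ gives
\[\|\phi\|^2\le C\big(\|\Sigma^{1/2}\phi\|^2+\|X'^*\phi\|^2+\|\a\|^2\big).\]
Using \eqref{eq:chern} and absorbing the term $N^{-1/4}(\log N)^2\|\phi\|^2$, we obtain
\begin{equation}\label{eq:compare}
\|P\mathcal B\a\|\le C(\log N)\big(\|\Sigma^{1/2}\mathcal B\a\|+\|\a\|\big)\qquad\text{for all }\a\in\C^{n+N}.
\end{equation}

Add to $\Omega_k$ the condition that \eqref{eq:chern} holds for the columns $i>k$. Apply \eqref{eq:compare} on both sides of the symmetric matrix $\hA$. Since $r_k\le2N$, on $\Omega_k$ we get
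\[N^{-1/2}\|P\hA\a\|+N^{-1}\|P\hA P\|_F\le C(\log N)^2r_k^{-1/2},\qquad N^{-1}\|P\hA P\|\le C(\log N)^2\omega_k.\]
With these bounds, Assumption \ref{as:prop} gives \eqref{eq:input}.

In the argument for \eqref{eq:lln}, the deviation is now at most $\varphi\sqrt q\,N^{-1}\|P\cG_k^BT\|_F^2$. By \eqref{eq:compare}, \eqref{eq:lln} still holds after subtracting $(q/N)\|T\|_F^2$ from its right side. This adds $C\|T\|_F^2\le C'$ to the right side of \eqref{eq:transfer}. Because $|w|\asymp1$ and $\ell\le N$, the only effect is to enlarge $C_0$.\qed

\section{Analysis of sharpness}

\begin{proof}[Proof of Proposition \ref{prop:sharp}(a)]
We have $\e_i^*\cM\a=0$, and Ward's identity gives $\eta\sum_i|\e_i^*\cG\a|^2=\Im\a^*\cG\a$. On $\bD_\tau$ we have $\psi\le N^{-\tau/2}\Im m$. So by Theorem \ref{thm:aniso}(a), w.o.p.\ $\Im\a^*\cG\a=(1+O(N^{-\tau/4}))|\a|_z^2\Im m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}(b)]
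Let $\Sigma$ be a projection of rank $j\ge1$, and put $\gamma=j/N$ and $x_0=1+\gamma$. Then $\mu$ has mean $\gamma$, mass $(1-\gamma)_+$ at $0$, and its remaining mass in $[x_0-2\sqrt\gamma,x_0+2\sqrt\gamma]$. Fix a small $\tau>0$. Choose $r\in\{N^\tau\sqrt\gamma,4N^\tau\sqrt\gamma\}$ such that $r\le x_0/2$ or $r\ge2x_0$, and let $\Gamma$ be the circle $|z-x_0|=r$.

On $\Gamma$ we have $d(z)\ge r/2$ and $|z|\ge1/2$. If $\gamma<1$, then $(2r+2)^{-2}\le N\psi^2\le C$ on $\Gamma$. If $\gamma\ge1$, then $N\psi^2\asymp r^{-2}$. In both cases $\Gamma\subset\bD_\tau^*$.

Apply exact separation at $x_0\pm r$, and recall that $\widetilde K$ has rank at most $j$. It follows that w.o.p.\ all nonzero eigenvalues lie inside $\Gamma$, and all eigenvalues do if $\gamma\ge1$. No eigenvalue is closer than $r/20$ to $\Gamma$. Thus $f=\widetilde R_{ii}-m$ has derivative $O(r^{-2})$ on $\Gamma$, and a net argument makes the bound $f\prec\psi$ simultaneous on $\Gamma$. Let $x_1=0$ if $\gamma<1$, and $x_1=x_0$ otherwise. By Cauchy's formula,
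\[\frac{\y_i^*\Sigma\y_i-j}N=\widetilde K_{ii}-\gamma=-\frac1{2\pi i}\oint_\Gamma(z-x_1)f(z)\,dz\prec N^{2\tau}\sqrt{\gamma/N}.\]
Since $\tau$ is arbitrary, $\y_i^*\Sigma\y_i-j\prec\sqrt j$ uniformly over projections.

Now let $A\succeq0$ be real with eigenvalues $\alpha_1\ge\cdots\ge\alpha_n\ge\alpha_{n+1}=0$. Then $A=\sum_j(\alpha_j-\alpha_{j+1})\Sigma_j$, where $\Sigma_j$ is a projection of rank $j$. As $n\le N^C$, a union bound gives
\[\y_i^*A\y_i-\Tr A\prec\sum_j(\alpha_j-\alpha_{j+1})\sqrt j\le\sum_j\frac{\alpha_j}{\sqrt j}\le\|A\|_F\sqrt{1+\log n}.\]
For general $A$, symmetrize and split the real and imaginary parts into positive and negative parts.
\end{proof}

\end{document}
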